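\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\RE}{Re}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbC}{\mathbb C}
\newcommand{\mean}{\mathfrak m}
\newcommand{\e}{\varepsilon}
\newcommand{\AU}{A^{\cU}_\alpha}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cstar}{$\mathrm{C}^*$}
\newcommand{\cst}{\mathrm{C}^*}

\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Covariant irreducible representations of flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

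\begin{document}

\begin{abstract}
We prove that a flow on a separable, simple, unital \cstar-algebra has a covariant irreducible representation if and only if it fixes every unitary that implements one of its automorphisms. This solves the unital case of a problem of Kishimoto and gives a bicommutant theorem for flows.
\end{abstract}
\maketitle

A \emph{flow} on a \cstar-algebra $A$ is a point-norm continuous action $\alpha$ of $\bbR$. A representation $\pi$ of $A$ is \emph{covariant} if $\pi\circ\alpha_t=\Ad u_t\circ\pi$ for a strongly continuous unitary group $u$. Covariant representations always exist, and so do irreducible ones, but it is not clear when a representation can be both.

In 1983 Kishimoto took up this problem for actions of the circle, the real line and countable abelian groups on separable simple \cstar-algebras (\cite{Kis83}). He proved that every circle action has an invariant pure state, and that for periodic automorphisms the only obstruction is Connes' outer invariant. For flows the answer is positive under additional assumptions, such as the existence of a ground state (as for approximately inner flows on unital algebras, \cite{PS}) or of sufficiently many central sequences (\cite{Kis87}). The existence of covariant irreducible representations has since been used as a hypothesis (see e.g.\ \cite{BKR97}, \cite{BKR08}). For compact groups it belongs to the theory of quasi-product actions (\cite{BEEK}, \cite{BEK}, \cite{Izu}), whose methods rely on the discreteness of the dual. In the present note we solve the problem for flows on unital algebras.

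A flow is \emph{outer} if $\alpha_t$ is outer for all $t\neq0$. For a self-adjoint $h\in A$, the flow $\alpha^h$ is obtained by adding $i[h,\cdot\,]$ to the generator of $\alpha$.

\begin{theorem}\label{T1}
Assume $\alpha$ is a flow on a separable, simple, unital \cstar-algebra~$A$. The following are equivalent.
\begin{enumerate}
\item $A$ has a covariant irreducible representation.
\item There are self-adjoint $h\in A$ of arbitrarily small norm such that $\alpha^h$ has an invariant pure state.
\item Every unitary $w\in A$ such that $\Ad w=\alpha_t$ for some $t$ is $\alpha$-invariant.
\end{enumerate}
In particular, these conditions hold if $\alpha$ is outer. In this case the GNS representation of a generic\footnote{That is, of every pure state in a dense $G_\delta$ set.} pure state of $A\rtimes_\alpha\bbR$ is irreducible on $A$.
\end{theorem}

Nothing is assumed about nuclearity or about the Connes spectrum. Condition (3) can fail (see \S\ref{S.last}), but it is often automatic.

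\begin{corollary}\label{C2}
Assume $A$ is separable, simple and unital, has a tracial state, and $K_1(A)$ is a torsion group. Then every flow on $A$ has a covariant irreducible representation. This applies to all simple unital AF algebras and to the Jiang--Su algebra.
\end{corollary}

Let $\AU$ be the subalgebra of the ultrapower\footnote{We fix a free ultrafilter $\cU$ on $\bbN$.} $A^{\cU}$ given by the bounded sequences $(a_n)$ for which the functions $t\mapsto\alpha_t(a_n)$ are equicontinuous. It carries a flow, also denoted $\alpha$. Let $\lambda_t$ be the canonical unitary multipliers of $A\rtimes_\alpha\bbR$, and let $M_c$ be the algebra of all multipliers $m$ such that $t\mapsto\lambda_tm\lambda_t^*$ is norm-continuous.

\begin{theorem}\label{T3}
Assume $\alpha$ is a flow on a separable, simple, unital \cstar-algebra~$A$. The following are equivalent.
\begin{enumerate}
\item $\alpha$ is outer and its Connes spectrum is $\bbR$.
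\item For every $p\in\bbR$ there is a nonzero $x\in A'\cap\AU$ such that $\alpha_t(x)=e^{ipt}x$ for all $t$.
\item $(A'\cap\AU)'\cap M_c=A$, with the commutant computed in $M(A\rtimes_\alpha\bbR)^{\cU}$.
\item $\alpha$ acts faithfully on $A'\cap\AU$.
\end{enumerate}
\end{theorem}

The closest earlier result is on the von Neumann algebra side. Houdayer and Marrakchi recently proved that an outer flow with full Connes spectrum on the hyperfinite II$_1$ factor acts faithfully on the equicontinuous central sequence algebra, and they solved Connes' bicentralizer problem by the same method (\cite{HM}). Theorem~\ref{T3} is a \cstar-analogue of the former result, with norm estimates and with neither a trace nor amenability at hand.

The proofs follow the method of Farah's bicommutant theorem (\cite{Far}). One takes the ultrapower of an algebra together with a Hilbert space on which it acts. Saturation turns states of separable subalgebras into vector states, and convexity arguments such as Day's trick bring information from the weak closure back to the algebra. Here the Hilbert space is a standard form, and the method produces a separable extension of $A$ with an invariant pure state.

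\subsection*{Acknowledgments}
Lemmas~\ref{L.sat} and~\ref{L.Day} are variants of \cite[Lemmas~2.3 and~3.1]{Far}. The resonance phenomenon used in \S\ref{S.res}, and the fact that it forces a discrete spectrum, are due to Houdayer and Marrakchi (\cite{HM}). We need it in a different setting and give a proof by averaging along the flow (see also \cite{OAI} for related work on modular flows). The group $V$ of Lemma~\ref{L.V} is modelled on the bicentralizer flow of \cite{AHHM}, and the use of the minimal tensor product in \S\ref{S.ideals} on \cite{Mar}. Lemma~\ref{L.var} is due to Pusz--Woronowicz and Kosaki (\cite{PW}, \cite{Kos}). The connection between covariant irreducible representations and central sequences goes back to \cite{Kis87}; what is new in Theorem~\ref{T3} is that outerness suffices.

\section{Saturation and standard forms}\label{S.sat}

Until \S\ref{S.last}, $\alpha$ is a flow on a separable, simple, unital \cstar-algebra $A$. For $g\in L^1(\bbR)$ we write $\alpha_g=\int g(t)\alpha_t\,dt$, and similarly for unitary groups. The map $\alpha_g$, applied coordinatewise, sends $A^{\cU}$ into $\AU$. A \cstar-subalgebra of $\AU$ is \emph{admissible} if it is separable, $\alpha$-invariant and includes $A$. A state is \emph{ergodic} if it is an extreme point of the set of invariant states. Square brackets around a set of vectors denote its closed linear span. Standard facts on crossed products can be found in \cite{Ped} and \cite{Wil}, and those on tensor products and injectivity in \cite{BO}.

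Let $M\supseteq A$ be the weak closure of $A$ in some covariant representation, and let $(M,\cH,J,P)$ be its standard form (\cite{Haa}). We write
\[
L_a\zeta=a\zeta,\qquad R_b\zeta=\zeta b=Jb^*J\zeta .
\]
The following facts hold in every standard form.
\begin{enumerate}
\item[(S1)] Every normal positive functional $\psi$ is induced by a unique $\xi_\psi\in P$, and $\|\xi_\psi-\xi_\varphi\|^2\leq\|\psi-\varphi\|$.
\item[(S2)] If $J\zeta=\zeta$ then $\zeta=\zeta_+-\zeta_-$, where $\zeta_\pm$ is the point of $P$ nearest to $\pm\zeta$, and $M\zeta_+\perp M\zeta_-$.
\item[(S3)] If $\xi\in P$ has support $s\in M$, then $[M\xi]=\cH s$ and $[\xi M]=s\cH$. The vector $\xi$ is cyclic and separating for $sMs$ on $s\cH s$, and its modular conjugation is the restriction of $J$.
\end{enumerate}
The flow is canonically implemented on $\cH$ by a unitary group $U_t=e^{itX}$ that commutes with $J$ and preserves $P$. Let
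\[
k:=(1+X^2)^{-1}=\tfrac12\int e^{-|t|}U_t\,dt .
\]

The norm ultrapower $B(\cH)^{\cU}$ acts faithfully on $\cH^{\cU}$. By a theorem of Raynaud (\cite{Ray}, see \cite[\S3]{AH}), the weak closure of the norm ultrapower of $M$ is in standard form on $\cH^{\cU}$, with conjugation $J^{\cU}$ and cone $P^{\cU}$. The Kaplansky Density Theorem, applied in each coordinate, shows that $A^{\cU}$ has the same weak closure.

A vector $\zeta=(\zeta_n)$ in $\cH^{\cU}$ is \emph{fixed} if $k\zeta=\zeta$. By the spectral theorem this is equivalent to
\[
\lim_{n\to\cU}\sup_{|t|\leq r}\|U_t\zeta_n-\zeta_n\|=0\qquad\text{for all }r>0 .
\]

\begin{lemma}\label{L.sat}
\begin{enumerate}
\item Every pure state of a separable unital \cstar-subalgebra $Z$ of $B(\cH)^{\cU}$ is induced by a vector in $\cH^{\cU}$.
\item Every invariant state $\omega$ of an admissible algebra $E$ is induced by a fixed vector in $P^{\cU}$.
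\end{enumerate}
\end{lemma}

\begin{proof}
By countable saturation (that is, by a diagonal argument), the states of a separable $Z$ induced by vectors in $\cH^{\cU}$ form a weak$^*$-closed set. The same applies to vectors in $P^{\cU}$. This proves (1), since in a faithful representation every pure state is a limit of vector states.

(2) The states of $E$ of the form $(a_n)\mapsto\lim_{n\to\cU}\psi_n(a_n)$, with $\psi_n$ normal states of $M$, form a convex set. The supremum of their values at a self-adjoint element is the maximum of its spectrum. By the Hahn--Banach theorem they are therefore weak$^*$-dense in the state space of $E$.

Fix a finite $F\subseteq E$ and $r>0$, and let $g=r^{-1}1_{[0,r]}$. Choose $(\psi_n)$ whose limit is within $1/r$ of $\omega$ on $\alpha_g(F)$, and let $\xi_n\in P$ induce $\psi_n\circ\alpha_g$. The state induced by $\xi=(\xi_n)$ is within $1/r$ of $\omega$ on $F$. By (S1) we have $\|U_t\xi_n-\xi_n\|^2\leq2|t|/r$, hence $(k\xi|\xi)\geq1-1/r$. It remains to let $F$ and $r$ grow and apply the first paragraph to $\cst(E,k)$.
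\end{proof}

\section{A minimal invariant state}\label{S.min}

For a unit vector $\xi$ in a positive cone, the form $(a\xi b|\xi)$ is a product of two states exactly when $\xi$ induces a pure state. We shall look for pure states by minimizing $(a\xi a^*|\xi)$.

If $B$ is a unital \cstar-algebra and $a\in B$, let $W(B,a)$ be the set of all elements
\[
\frac1\pi\int_0^\infty\bigl(x_r^*x_r+r^{-1}(a-x_r)(a-x_r)^*\bigr)r^{-1/2}\,dr,
\]
where $r\mapsto x_r\in B$ is a step function with finitely many steps, equal to $a$ near $0$ and to $0$ near $\infty$. For a state $\psi$ of $B$ let
\[
Q_B(\psi,a):=\inf\{\psi(b):b\in W(B,a)\}.
\]

\begin{lemma}\label{L.var}
Suppose $B$ is represented with weakly dense range in a von Neumann algebra in standard form, and $\psi$ is induced by a vector $\xi$ in the positive cone. Then $Q_B(\psi,a)=(a\xi a^*|\xi)$.
\end{lemma}

\begin{proof}
Let $s$ be the support of $\xi$, let $\Delta$ be its modular operator as in (S3), and let $\eta=sas\xi$. Then $(a\xi a^*|\xi)=(a\xi|\xi a)=(\Delta^{1/2}\eta|\eta)$. Consider
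\[
\mu(r):=\inf_{x\in B}\bigl(\|x\xi\|^2+r^{-1}\|(a-x)^*\xi\|^2\bigr).
\]
By density, $x$ may range over the von Neumann algebra. We have $\|x\xi\|\geq\|sxs\xi\|$ and $\|(a-x)^*\xi\|\geq\|s(a-x)^*s\xi\|$, and both become equalities when $x$ is replaced with $sxs+sa(1-s)$. Therefore
\[
\mu(r)=\inf_{\zeta\in\operatorname{dom}\Delta^{1/2}}\bigl(\|\zeta\|^2+r^{-1}\|\Delta^{1/2}(\eta-\zeta)\|^2\bigr)=(\Delta(r+\Delta)^{-1}\eta|\eta).
\]
On compact subsets of $(0,\infty)$ this infimum is uniformly approached by step functions, and the two tails of the integral are arbitrarily small. Hence $Q_B(\psi,a)=\frac1\pi\int_0^\infty\mu(r)r^{-1/2}\,dr=(\Delta^{1/2}\eta|\eta)$.
\end{proof}

Every state is of the form considered in Lemma~\ref{L.var}. In particular $Q_B(\psi,\cdot)$ is always norm-continuous.

\begin{lemma}\label{L.cont}
If $\psi$ is induced by a fixed unit vector $\xi\in P^{\cU}$, then $Q_{\AU}(\psi,a)=(a\xi a^*|\xi)$ for all $a\in\AU$.
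\end{lemma}

\begin{proof}
Raynaud's theorem and Lemma~\ref{L.var} give $(a\xi a^*|\xi)=Q_{A^{\cU}}(\psi,a)\leq Q_{\AU}(\psi,a)$. If $g$ is a probability density, then $\alpha_g\colon A^{\cU}\to\AU$ is unital and completely positive, and it preserves $\psi$ because $\xi$ is fixed. By applying it to step functions and using the Kadison--Schwarz inequality we obtain $Q_{\AU}(\psi,\alpha_g(a))\leq Q_{A^{\cU}}(\psi,a)$. Now let $g$ concentrate at $0$.
\end{proof}

\begin{prop}\label{P.min}
There are an admissible algebra $E$ and an ergodic state $\omega$ of $E$ such that every fixed vector $\zeta\in P^{\cU}$ that induces $\omega$ satisfies
\[
(a\zeta a^*|\zeta)=Q_E(\omega,a)\qquad\text{for all }a\in E.
\]
\end{prop}

\begin{proof}
We construct an increasing sequence of admissible algebras $E_n$ with ergodic states $\omega_n$ that extend one another. Start with $E_1=A$ and any ergodic state. Given $E_n$, $\omega_n$ and $a_n\in E_n$, let $r_n$ be the infimum of $Q_{\AU}(\psi,a_n)$ over all invariant states $\psi$ of $\AU$ that extend $\omega_n$. Choose such $\psi$ and $b\in W(\AU,a_n)$ with $\psi(b)<r_n+1/n$. Choose an admissible $E_{n+1}\supseteq E_n$ such that $b\in W(E_{n+1},a_n)$. Since $\omega_n$ is ergodic, its invariant extensions to $E_{n+1}$ form a closed face of the set of invariant states. This face has an extreme point $\omega_{n+1}$ such that $\omega_{n+1}(b)\leq\psi(b)$.

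Let $E$ be the closure of $\bigcup_nE_n$ and let $\omega$ be the common extension of all $\omega_n$. It is clearly ergodic. By bookkeeping we can assure that every element of $E$ is a limit of a subsequence of $(a_n)$. If $\psi$ is any invariant extension of $\omega$ to $\AU$, then
\[
Q_{\AU}(\psi,a_n)\leq Q_E(\omega,a_n)<r_n+1/n\leq Q_{\AU}(\psi,a_n)+1/n .
\]
Hence $Q_{\AU}(\psi,\cdot)=Q_E(\omega,\cdot)$ on $E$, and Lemma~\ref{L.cont} applies.
\end{proof}

Fix $E$ and $\omega$ as in Proposition~\ref{P.min}. Use Lemma~\ref{L.sat} to choose a fixed vector $\xi=(\xi_n)\in P^{\cU}$ that induces $\omega$, with $\|\xi_n\|=1$ for all $n$. Let $M_\omega$ be the weak closure of $E$ in the GNS representation of $\omega$, and let $\xi_\omega$ be the vector inducing $\omega$ in the positive cone of its standard form. By Lemma~\ref{L.var} and polarization,
\begin{equation}\label{Eq.same}
(a\zeta b|\zeta)=(a\xi_\omega b|\xi_\omega)\qquad(a,b\in E)
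\end{equation}
for every fixed $\zeta\in P^{\cU}$ that induces $\omega$. We can therefore identify
\[
\cK:=[E\xi E]\subseteq\cH^{\cU}
\]
with the standard Hilbert space of $M_\omega$, and $\xi$ with $\xi_\omega$.

We have $U_t(a\xi b)=\alpha_t(a)\xi\alpha_t(b)$. Thus $U$ restricts to a strongly continuous group on $\cK$, which implements an extension of $\alpha$ to $M_\omega$. Its generator is again denoted $X$. Since $\xi$ is fixed and $E\subseteq\AU$, the integral $U_g$ computed on $\cK$ agrees with the one computed coordinatewise. In particular $k$ restricts to $(1+X^2)^{-1}$.

Let $s\in M_\omega$ be the support of $\xi$, and let
\[
N:=sM_\omega s,\qquad H:=s\cK s=[N\xi]=[E\xi]\cap[\xi E].
\]
The state $\omega$ is pure if and only if $N=\bbC$. In any case, the only $\alpha$-invariant elements of $N$ are scalars. Indeed, if $y\in N_+$ is invariant then $a\mapsto(a\xi y|\xi)$ is an invariant positive functional on $E$ dominated by $\|y\|\omega$. It is a multiple of $\omega$, and hence $\xi y\in\bbC\xi$.

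Let $Z\subseteq B(\cH)^{\cU}$ be the \cstar-algebra generated by $k$ and all $L_a$ and $R_a$ for $a\in E$. A state $\Phi$ of $Z$ is a \emph{coupling} if $\Phi(L_a)=\Phi(R_a)=\omega(a)$ for all $a\in E$. By the Cauchy--Schwarz inequality, a coupling defines a contraction $T_\Phi\colon[E\xi]\to[\xi E]$ via
\[
(T_\Phi a\xi|\xi b)=\Phi(R_b^*L_a).
\]

\begin{prop}\label{P.rigid}
For all $\eta\in H$ and $\e>0$ there is $\delta>0$ such that every coupling $\Phi$ with $\Phi(k)>1-\delta$ satisfies $\|T_\Phi\eta-\eta\|<\e$.
\end{prop}

\begin{proof}
The set of couplings is weak$^*$-compact, and $\Phi\mapsto(T_\Phi\eta|\eta)$ is continuous. Since $T_\Phi$ is a contraction, it suffices to prove $\RE(T_\Phi\eta|\eta)=\|\eta\|^2$ when $\Phi(k)=1$. For such $\Phi$ we claim that
\begin{equation}\label{Eq.rigid}
\Phi\bigl((L_a-R_b)^*(L_a-R_b)\bigr)\leq4\|a\xi-\xi b\|^2\qquad(a,b\in E).
\end{equation}
The left-hand side equals $\|a\xi\|^2+\|\xi b\|^2-2\RE(T_\Phi a\xi|\xi b)$, so the conclusion follows from \eqref{Eq.rigid} by letting both $a\xi$ and $\xi b$ converge to $\eta$.

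If a state of $Z$ takes value $1$ at $k$, then each of its extensions to $B(\cH)^{\cU}$ takes value $1$ at every $U_t$. Its compositions with $L$ and $R$ are therefore invariant states of $E$. As $\omega$ is ergodic, the couplings with $\Phi(k)=1$ form a closed face of the state space of $Z$. By the Krein--Milman theorem it suffices to prove \eqref{Eq.rigid} when $\Phi$ is pure. By Lemma~\ref{L.sat}, $\Phi$ is then induced by a fixed unit vector $\zeta\in\cH^{\cU}$.

Apply (S2) coordinatewise to $(\zeta+J\zeta)/2$ and $(\zeta-J\zeta)/2i$. This gives
\[
\zeta=\zeta^1-\zeta^2+i\zeta^3-i\zeta^4,\qquad\zeta^j\in P^{\cU},\qquad\textstyle\sum_j\|\zeta^j\|^2=1 .
\]
The nearest point map is Lipschitz and commutes with $U_t$, hence every $\zeta^j$ is fixed. Both $\zeta$ and $J\zeta$ induce $\omega$ on $E$, because $\Phi$ is a coupling. By the orthogonality in (S2), $\|a\zeta^j\|^2\leq\omega(a^*a)$ for all $a\in E$. Since $\omega$ is ergodic, $\zeta^j$ induces $\|\zeta^j\|^2\omega$. Now \eqref{Eq.same} implies $\|a\zeta^j-\zeta^jb\|=\|\zeta^j\|\,\|a\xi-\xi b\|$, and \eqref{Eq.rigid} follows by summing over $j$.
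\end{proof}

\section{Resonance}\label{S.res}

In this section all operators are restricted to $H$. Fix a mean $\mean$ on $\ell^\infty(\bbR)$ invariant under translations and under $t\mapsto-t$. Means of operators are taken in the weak operator topology. Since invariant elements of $N$ are scalars,
\begin{equation}\label{Eq.erg}
\mean_t\,\alpha_t(y)=\omega(y)1\qquad(y\in N).
\end{equation}

The Arveson spectrum $\Sp(h)$ of $h\in N$ is the support of the spectral measure of $X$ at $h\xi$. Recall that $\Sp(h^*)=-\Sp(h)$ and that $\Sp(hh')$ is included in the closure of $\Sp(h)+\Sp(h')$. For an open interval $I$, the vectors $h\xi$ with $\Sp(h)\subseteq I$ are dense in $1_I(X)H$. We say that $h$ is \emph{normalized} if $\|h\xi\|=1$.

Let $\Sigma$ be the spectrum of $X$ on $H$. If $h$ and $h'$ are normalized then $\mean_t\|\alpha_t(h)h'\xi\|^2=1$ by \eqref{Eq.erg}, so $\alpha_t(h)h'\neq0$ for some $t$. It follows that $\Sigma$ is a closed subgroup of $\bbR$.

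For a normalized $h$ and $y\in N$ let
\[
\Theta_h(y):=\mean_t\,\alpha_t(h)^*y\,\alpha_t(h).
\]
This map is completely positive and commutes with $\alpha$. By \eqref{Eq.erg} it is unital, and $\omega(\Theta_h(y))=\mean_t\,\omega(h^*\alpha_{-t}(y)h)=\omega(y)$. Therefore $K_h(y\xi):=\Theta_h(y)\xi$ defines a contraction on $H$ that commutes with $U$.

\begin{lemma}\label{L.V}
There is a strongly continuous unitary representation $V$ of $\Sigma$ on $H$, commuting with $U$, with the following property. For all $\eta\in H$ and $\e>0$ there is $\delta>0$ such that $\|K_h\eta-V_p\eta\|\leq\e$ whenever $p\in\Sigma$, $h$ is normalized and $\Sp(h)\subseteq(p-\delta,p+\delta)$.
\end{lemma}

\begin{proof}
Suppose $h_1,\dots,h_n$ are normalized. Let $\zeta(\bar t)=\alpha_{t_1}(h_1)\cdots\alpha_{t_n}(h_n)\xi$, and define a state of $Z$ by
\[
\Phi(z):=\mean_{t_n}\cdots\mean_{t_1}(z\zeta(\bar t)|\zeta(\bar t)).
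\]
Since the left and right actions commute,
\begin{equation}\label{Eq.Phi}
\Phi(R_b^*L_a)=(\Theta_{h_n}\cdots\Theta_{h_1}(sas)\xi\,|\,\xi b)\qquad(a,b\in E).
\end{equation}
Thus $\Phi$ is a coupling and $T_\Phi$ agrees with $K_{h_n}\cdots K_{h_1}$ on $H$. If
\begin{equation}\label{Eq.sum}
\Sp(h_1)+\dots+\Sp(h_n)\subseteq[-2\delta,2\delta]
\end{equation}
then $\Phi(k)\geq(1+4\delta^2)^{-1}$. By Proposition~\ref{P.rigid}, for given $\eta$ and $\e$ there is $\delta$ such that \eqref{Eq.sum} implies
\begin{equation}\label{Eq.prod}
\|K_{h_n}\cdots K_{h_1}\eta-\eta\|<\e .
\end{equation}

Fix $p\in\Sigma$ and a normalized $h'$ with spectrum in $(-p-\delta,-p+\delta)$. For every normalized $h$ with spectrum in $(p-\delta,p+\delta)$ we have
\[
\|K_h\eta-K_{h'}^*\eta\|^2\leq2\|\eta\|^2-2\RE(K_{h'}K_h\eta|\eta)\leq2\e\|\eta\| .
\]
Hence $K_h$ converges strongly to a contraction $V_p$ as $\Sp(h)$ shrinks to $p$, uniformly in $p$. Clearly $V_0=K_1=1$. By \eqref{Eq.prod} with $n=3$ we have $V_pV_qV_r=1$ whenever $p+q+r=0$. Thus $V$ is a representation by invertible contractions, hence by unitaries. It is continuous by \eqref{Eq.prod} with $n=1$.
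\end{proof}

\begin{lemma}\label{L.res}
Suppose $\Sigma=\bbR$ and write $V_p=e^{ipY}$. If $(x,y)$ and $(x',y')$ belong to the joint spectrum of $X$ and $Y$, then $xy'+x'y\in2\pi\bbZ$.
\end{lemma}

\begin{proof}
Let $\cB$ be the Hilbert space obtained from the bounded functions $\bbR\to H$ and the semi-inner product $\mean_t(f(t)|f'(t))$. By \eqref{Eq.erg} the formulas
\[
S(h\xi\otimes y\xi)(t)=\alpha_t(h)y\xi,\qquad S'(h\xi\otimes y\xi)(t)=y\alpha_t(h)\xi\qquad(h,y\in N)
\]
define isometries $S,S'\colon H\otimes H\to\cB$. Both intertwine $U\otimes1$ with the translation group of $\cB$. For a normalized $h$ and $\eta,\eta'\in H$ we have
\[
(S'(h\xi\otimes\eta)\,|\,S(h\xi\otimes\eta'))=(K_h\eta|\eta').
\]

Fix $\eta$ and $\e$ and let $\delta$ be as in Lemma~\ref{L.V}. Partition $\bbR$ into intervals $I_j$ of length $\delta/2$ and pick $p_j\in I_j$. For $\zeta\in H$ let $\zeta_j=1_{I_j}(X)\zeta$. By the last formula and density,
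\[
\|S'(\zeta_j\otimes\eta)-S(\zeta_j\otimes V_{p_j}\eta)\|^2\leq2\e\|\eta\|\,\|\zeta_j\|^2 .
\]
The translation group is strongly continuous on the closed span of the ranges of $S$ and $S'$, and the vector on the left-hand side lies in its spectral subspace for $I_j$. These vectors are therefore pairwise orthogonal, and
\[
\textstyle\bigl\|S'(\zeta\otimes\eta)-S\bigl(\sum_j\zeta_j\otimes V_{p_j}\eta\bigr)\bigr\|^2\leq2\e\|\eta\|\,\|\zeta\|^2 .
\]
By letting $\e$ and $\delta$ tend to $0$ we obtain $S'=Se^{iX\otimes Y}$.

Let $\mathsf F$ be the flip of $H\otimes H$. Since $\mean$ is symmetric, $(\Upsilon f)(t)=U_tf(-t)$ defines a unitary on $\cB$, and $\Upsilon^2=1$. Direct computation gives $\Upsilon S=S'\mathsf F=Se^{iX\otimes Y}\mathsf F$. Therefore
\[
1=(e^{iX\otimes Y}\mathsf F)^2=e^{iX\otimes Y}e^{iY\otimes X}.
\]
The continuous function $e^{i(xy'+yx')}$ is thus equal to $1$ on the support of the product spectral measure, as required.
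\end{proof}

Consider the subgroup of $\bbR^2$ defined by
\[
\Lambda:=\{(\tau,p)\in\bbR\times\Sigma:V_p=U_\tau\text{ on }H\}.
\]
By a \emph{lattice} we mean a discrete cocompact subgroup of $\bbR^2$.

\begin{prop}\label{P.cases}
If $N\neq\bbC$ then one of the following holds.
\begin{enumerate}
\item[(a)] $\Lambda\supseteq\{0\}\times\bbR$.
\item[(b)] $N$ is injective, and $\Lambda$ contains a lattice or a point $(0,q)$ with $q\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose for a moment that $X$ has pure point spectrum on $H$. The projection to the eigenspace for $p$ sends $y\xi$ to $(\mean_t\,e^{-ipt}\alpha_t(y))\xi$. As invariant elements are scalars, every eigenspace is spanned by $w\xi$ for a unitary $w\in N$, and these unitaries commute up to scalars. So $N$ is generated by a nilpotent group of unitaries, and it is injective.

Since $N\neq\bbC$ we have $\Sigma\neq\{0\}$. If $\Sigma=q\bbZ$ with $q>0$, then $N$ is generated by a single unitary $w$ with $\Sp(w)=\{q\}$. Then $V_q=K_w=1$ and (b) holds.

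Assume $\Sigma=\bbR$, and let $\Sigma_2$ be the joint spectrum of $X$ and $Y$. Its projection to the first coordinate is dense in $\bbR$. If $\Sigma_2$ does not span $\bbR^2$, it lies on a line $y=cx$. Lemma~\ref{L.res} then implies $2cxx'\in2\pi\bbZ$ for all $x$ and $x'$. Hence $c=0$, $V$ is trivial, and (a) holds.

Otherwise $\Sigma_2$ contains two linearly independent points. The form $xy'+x'y$ is nondegenerate, so Lemma~\ref{L.res} implies that $\Sigma_2$ is countable. Thus $X$ has pure point spectrum and $N$ is injective. The same lemma gives $V_xU_y=1$, that is $(-y,x)\in\Lambda$, for all $(x,y)\in\Sigma_2$. Hence $\Lambda$ contains a lattice.
\end{proof}

\section{Outerness and ideals}\label{S.ideals}

We now use outerness to exclude both cases of Proposition~\ref{P.cases}. Let
\[
D:=(A\otimes_{\max}A^{\op})\rtimes\bbR,\qquad D_0:=(A\otimes_{\min}A^{\op})\rtimes\bbR
\]
be the crossed products by the flow $\alpha_t\otimes\alpha_t$, and let $\kappa\colon D\to D_0$ be the quotient map. The group $\bbR^2$ acts on both algebras by
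\[
\gamma_{(\tau,p)}(a\otimes b)=\alpha_\tau(a)\otimes b,\qquad\gamma_{(\tau,p)}(\lambda_t)=e^{ipt}\lambda_t .
\]
The covariant pair $a\otimes b\mapsto L_aR_b$, $\lambda_t\mapsto U_t$ defines representations $\sigma_{\cH}$ and $\sigma_{\cK}$ of $D$ on $\cH$ and $\cK$. The latter is a subrepresentation of the ultrapower of the former, hence $\ker\sigma_{\cH}\subseteq\ker\sigma_{\cK}$.

\begin{lemma}\label{L.inv}
The ideal $\ker\sigma_{\cK}$ is invariant under $\gamma_{(\tau,p)}$ for all $(\tau,p)\in\Lambda$.
\end{lemma}

\begin{proof}
Define $D_E$, the action $\gamma$ and a representation $\sigma$ of $D_E$ on $\cK$ as above, with $E$ in place of $A$. The natural map $D\to D_E$ is equivariant, so it suffices to prove that $\ker\sigma$ is invariant.

For a normalized $h\in N$, the state $\Phi_h(z)=\mean_t(\sigma(z)U_th\xi|U_th\xi)$ of $D_E$ vanishes on $\ker\sigma$. Let $z=(a\otimes b)\lambda_g$ with $g\in L^1(\bbR)$, and let $c=\int g(t)e^{ipt}\,dt$. As $\Sp(h)$ shrinks to $p$ we have $\|U_gh\xi-ch\xi\|\to0$. By \eqref{Eq.Phi} and Lemma~\ref{L.V},
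\[
\Phi_h(z)\to c\,(V_psa\xi|\xi b^*)=c\,(\alpha_\tau(a)\xi b|\xi)=(\sigma(\gamma_{(\tau,p)}(z))\xi|\xi).
\]
Elements of this form span a dense subspace of $D_E$. Hence the state on the right-hand side vanishes on the ideal $\ker\sigma$. Since $\xi$ is cyclic, so does $\sigma\circ\gamma_{(\tau,p)}$. As $\Lambda$ is a group, this completes the proof.
\end{proof}

\begin{lemma}\label{L.simple}
Suppose $\alpha$ is outer and $\Lambda_0$ is either $\{0\}\times q\bbZ$ for some $q\neq0$, or a lattice. Then $D_0$ has no nontrivial $\Lambda_0$-invariant ideals.
\end{lemma}

\begin{proof}
The algebra $B=A\otimes_{\min}A^{\op}$ is simple. If $\alpha_t\otimes\alpha_t$ is implemented by a unitary of $B$, then a nonzero slice $x\in A$ of this unitary satisfies $xa=\alpha_t(a)x$ for all $a\in A$. Then $x^*x$ and $xx^*$ are scalars, $\alpha_t$ is inner, and $t=0$. The reduced crossed product of a simple \cstar-algebra by an outer action of a discrete group is simple (\cite{Kis81}), and therefore $B\rtimes t_0\bbZ$ is simple for every $t_0\neq0$. For $t_0=2\pi/q$ we have
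\[
D_0\rtimes_\gamma(\{0\}\times q\bbZ)\cong(B\otimes C(\bbR/t_0\bbZ))\rtimes\bbR .
\]
By Green's imprimitivity theorem this algebra is Morita equivalent to $B\rtimes t_0\bbZ$, hence it is simple. This proves the first case. Equivalently, for $q\neq0$ all orbits of $\{0\}\times q\bbZ$ in the primitive ideal space $\Omega$ of $D_0$ are dense.

Now suppose $\Lambda_0$ is a lattice and $\Omega_0\subseteq\Omega$ is nonempty, closed and $\Lambda_0$-invariant. We need to prove $\Omega_0=\Omega$. Let $G=\bbR^2/\Lambda_0$, and let $G_q$ be the closure of the image of $\{0\}\times q\bbZ$ in $G$. Fix $x\in\Omega_0$ and let
\[
\Xi:=\{g\in G:gx\in\Omega_0\},\qquad G':=\{g\in G:\Xi-g\subseteq\Xi\}.
\]
The set $\Xi$ is well-defined, closed and nonempty. The set $G'$ is a closed subsemigroup of a compact group, and therefore a subgroup.

We claim that $G'+G_q=G$ for all $q\neq0$. Fix $g_0\in\bbR^2$. There is a net $h_i$ in $\{0\}\times q\bbZ$ such that $(h_i+g_0)x\to x$, and we may assume that its image in $G$ converges to some $h\in G_q$. For $g\in\Xi$, the elements $g-g_0-h_i$ of $G$ have lifts that converge in $\bbR^2$, and these lifts send $(h_i+g_0)x$ into $\Omega_0$. The action of $\bbR^2$ on $\Omega$ is jointly continuous, so $g-g_0-h\in\Xi$. Thus $g_0+h\in G'$, which proves the claim.

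Suppose $\chi$ is a character of $G$ trivial on $G'$. Every character of $\bbR$ has a nonzero element in its kernel, hence $\chi$ is trivial on $G_q$ for some $q\neq0$. By the claim $\chi$ is trivial. Therefore $G'=G$ and $\Xi=G$. So $\Omega_0$ includes the orbit of $x$, which is dense.
\end{proof}

\begin{prop}\label{P.pure}
If $\alpha$ is outer then $\omega$ is a pure state of $E$.
\end{prop}

\begin{proof}
Assume otherwise, so that $N\neq\bbC$. We first prove $\ker\sigma_{\cK}\subseteq\ker\kappa$, considering the two cases of Proposition~\ref{P.cases}.

In case (a), Lemma~\ref{L.inv} shows that $\ker\sigma_{\cK}$ is invariant under the dual action. By Takai duality it is equal to $I\rtimes\bbR$ for a proper invariant ideal $I$ of $A\otimes_{\max}A^{\op}$. The algebraic tensor product $A\odot A^{\op}$ is a simple ring, so the quotient by $I$ is one of its \cstar-completions. By the minimality of the spatial norm, $I$ vanishes in $A\otimes_{\min}A^{\op}$, as required.

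In case (b), $N$ is injective, and hence its left and right actions on $H$ define a representation of $N\otimes_{\min}N^{\op}$. The map $a\mapsto sas$ is completely positive, so the state $a\otimes b\mapsto(a\xi b|\xi)$ of $E\odot E^{\op}$ is continuous for the minimal norm. Its GNS space is $\cK$. Therefore $\sigma_{\cK}$ factors through $\kappa$, and $\kappa(\ker\sigma_{\cK})$ is a proper ideal of $D_0$. It is zero by Lemmas~\ref{L.inv} and~\ref{L.simple}.

In either case $\ker\sigma_{\cH}\subseteq\ker\kappa$. The covariant pair $a\otimes b\mapsto L_a\otimes R_b$, $\lambda_t\mapsto U_t\otimes U_t$ defines a representation of $D$ on $\cH\otimes\cH$ that factors through $\kappa$, and therefore through $\sigma_{\cH}$. Let $Z_A\subseteq B(\cH)$ be the \cstar-algebra generated by $k$ and all $L_a$ and $R_a$ for $a\in A$. It consists of multipliers of $\sigma_{\cH}(D)$, so we obtain a representation $\theta$ of $Z_A$ such that
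\[
\theta(L_aR_b)=L_a\otimes R_b,\qquad\theta(k)=\tfrac12\int e^{-|t|}\,U_t\otimes U_t\,dt .
\]
Since $Z\subseteq(Z_A)^{\cU}$, we can define a state of $Z$ by
\[
\Phi((z_n)):=\lim_{n\to\cU}(\theta(z_n)\,\xi_n\otimes\xi_n\,|\,\xi_n\otimes\xi_n).
\]
Then $\Phi(L_aR_b)=\omega(a)\omega(b)$ for $a,b\in E$, and $\Phi(k)=1$ because $\xi$ is fixed. Thus $\Phi$ is a coupling and $T_\Phi\eta=(\eta|\xi)\xi$. Proposition~\ref{P.rigid} implies $H=\bbC\xi$, contradicting $N\neq\bbC$.
\end{proof}

\section{Proof of Theorem~\ref{T1}}

Let $C:=A\rtimes_\alpha\bbR$, with the dual action $\hat\alpha_p(\lambda_t)=e^{ipt}\lambda_t$. Since $A$ is simple, $C$ has no nontrivial $\hat\alpha$-invariant ideals.

We first assume that $\alpha$ is outer and prove the last assertion of the theorem. Let $\ell:=\int_0^\infty e^{-t}\lambda_t\,dt$, a contraction in $C$, and let $(c_j)$ be a dense sequence in $C$. For $m\geq1$ and $x\in A$ let
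\[
d_m(x):=m\sum_{j\leq m}c_j^*(x-\ell)^*(x-\ell)c_j .
\]
Let $O_m$ be the set of all pure states $f$ of $C$ such that $f(d_m(x))<1$ for some contraction $x\in A$. It is open in the pure state space, which is Polish.

Suppose $f\in\bigcap_mO_m$ and $\rho$ is its GNS representation. Then $\rho(\ell)$ is a strong limit of contractions in $\rho(A)$. As $\rho(\ell)$ is a resolvent of the generator of the group $\rho(\lambda_t)$, we have $\rho(A)''=\rho(C)''$, and $\rho$ is irreducible on $A$. By the Baire Category Theorem it therefore suffices to prove that each $O_m$ is dense.

Fix a pure state $f_0$ and its neighbourhood $O$. By Choquet's lemma, the open slices form a neighbourhood basis at an extreme point of a compact convex set. Hence there is a positive $b$ in the unitization $\tilde C$ such that $f_0(b)<1$ and every pure state $f$ of $\tilde C$ with $f(b)<1$ restricts to an element of $O$.

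For $p\in\bbR$ let $\rho_p$ be the representation of $\tilde C$ on $\cH$ given by $a\mapsto L_a$ and $\lambda_t\mapsto e^{ipt}U_t$. Its ultrapower leaves $[E\xi]$ invariant. The intersection of the kernels in $C$ of these representations on $[E\xi]$ is a proper $\hat\alpha$-invariant ideal, so their direct sum is faithful on $C$ and on $\tilde C$. Since the spectrum of $b$ meets $[0,1)$, there are $p$ and a unit vector $\eta\in[E\xi]$ such that $(\rho_p(b)\eta|\eta)<1$.

By Proposition~\ref{P.pure}, $E$ acts irreducibly on $[E\xi]$. The Kaplansky Density Theorem provides a contraction $x\in E$ such that
\[
(\rho_p(b)\eta|\eta)+m\sum_{j\leq m}\|(x-\rho_p(\ell))\rho_p(c_j)\eta\|^2<1 .
\]
Represent $x$ by contractions $x_n\in A$ and $\eta$ by unit vectors $\eta_n\in\cH$. The same inequality holds in some coordinate $n$. Thus a state of $\tilde C$, and therefore also a pure state $f$, takes a value less than $1$ at $b+d_m(x_n)$. Then $f\in O\cap O_m$, and this completes the outer case.

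\smallskip
(3)$\Rightarrow$(1). By the above we may assume $\alpha_{t_0}=\Ad w$ for some $t_0>0$ and an invariant unitary $w$. Choose a positive continuous function $f$ on the circle, supported on a proper closed arc, such that $f(w)\neq0$. Choose a real continuous function $\vartheta$ on the circle such that $e^{it_0\vartheta(z)}=z$ on this arc, and let $h=\vartheta(w)$. Then $\beta_t=\Ad e^{-ith}\circ\alpha_t$ is a flow. It preserves the hereditary subalgebra $B=\overline{f(w)Af(w)}$, and $\beta_{t_0}$ is the identity on $B$.

Every circle action on a separable simple \cstar-algebra has an invariant pure state (\cite[\S2]{Kis83}). Apply this to $B$ and $\beta$. The unique extension of the resulting state to $A$ is pure and $\beta$-invariant. If $v_t$ implements $\beta$ in its GNS representation $\pi$, then the unitary group $\pi(e^{ith})v_t$ implements $\alpha$.

\smallskip
(1)$\Rightarrow$(3). If $\pi$ is irreducible, $u$ implements $\alpha$ and $\alpha_t=\Ad w$, then $\pi(w)$ is a scalar multiple of $u_t$. It commutes with the group $u$, and $\pi$ is faithful.

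\smallskip
(1)$\Rightarrow$(2). Let $\pi$ be irreducible and let $u_t=e^{itX_\pi}$ implement $\alpha$. Given $\e>0$, choose $p\in\bbR$ and a unit vector $\zeta$ in the domain of $X_\pi$ with $\|(X_\pi-p)\zeta\|<\e$. As $((X_\pi-p)\zeta|\zeta)$ is real, the Kadison Transitivity Theorem gives a self-adjoint $h\in A$ with $\|h\|<\e$ and $\pi(h)\zeta=-(X_\pi-p)\zeta$. Then $\zeta$ is an eigenvector of $X_\pi+\pi(h)$, and it induces an $\alpha^h$-invariant pure state.

\smallskip
(2)$\Rightarrow$(1). The flows $\alpha$ and $\alpha^h$ have the same covariant representations. \qed

\begin{proof}[Proof of Corollary~\ref{C2}]
Suppose $\alpha_{t_0}=\Ad w$. Every $\alpha_t(w)$ implements the same automorphism, so $\alpha_t(w)=e^{ipt}w$ for some $p\in\bbR$. By averaging, $A$ has an invariant tracial state $\tau$. If $\delta_\alpha$ is the generator of $\alpha$, then $v\mapsto-i\tau(v^*\delta_\alpha(v))$ induces a homomorphism $K_1(A)\to\bbR$ (see \cite{Con}). This homomorphism is zero and it sends the class of $w$ to $p$. Hence condition (3) of Theorem~\ref{T1} holds.
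\end{proof}

\section{Second dual and the proof of Theorem~\ref{T3}}

We shall use Day's trick (\cite{Day}) in the following form.

\begin{lemma}\label{L.Day}
Suppose $\Psi_0,\dots,\Psi_m$ are bounded linear maps on $A$ and $x\in A^{**}$ is a contraction such that $\|\Psi_0^{**}(x)\|>1-\e$ and $\|\Psi_j^{**}(x)\|<\e$ for $1\leq j\leq m$. Then some contraction in $A$ satisfies the same inequalities.
\end{lemma}

\begin{proof}
Choose $\varphi\in A^*$ of norm $1$ with $\RE\varphi(\Psi_0^{**}(x))>1-\e$. The contractions $y\in A$ with $\RE\varphi(\Psi_0(y))>1-\e$ form a convex set whose weak$^*$-closure contains $x$. Suppose its image under $(\Psi_1,\dots,\Psi_m)$ misses the open $\e$-ball of $A^m$. By the Hahn--Banach theorem, some functional of norm $1$ has real part at least $\e$ on this image. The same is then true at $(\Psi_j^{**}(x))_{j=1}^m$, which is impossible.
\end{proof}

If $\pi\colon A\to B(H_\pi)$ is irreducible, we identify $B(H_\pi)$ with a direct summand of $A^{**}$.

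\begin{lemma}\label{L.int}
Suppose $\pi$ is irreducible and $u$ implements $\alpha$ in $\pi$. Then $(\alpha_g)^{**}(x)=\int g(t)u_txu_t^*\,dt$ for all $g\in L^1(\bbR)$ and $x\in B(H_\pi)$.
\end{lemma}

\begin{proof}
Both sides are weak$^*$-continuous in $x$, so we may assume $x$ is a projection of rank one. It is the support of a pure state $\varphi$. If $d$ is a strictly positive contraction in the hereditary subalgebra $\{a\in A:\varphi(a^*a+aa^*)=0\}$, then $x$ is the weak$^*$-limit in $A^{**}$ of the sequence $(1-d)^n$. Since $\alpha_t^{**}(x)=u_txu_t^*$, the conclusion follows by the Dominated Convergence Theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
(1)$\Rightarrow$(2). Since $A$ is simple and the Connes spectrum is full, $C$ is prime (\cite[\S8.11]{Ped}). It is also separable, so the GNS representation of a generic pure state of $C$ is faithful. By Theorem~\ref{T1}, $C$ has a faithful representation $\rho$ whose restriction $\pi$ to $A$ is irreducible. Let $u_t=\rho(\lambda_t)$.

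We claim that $\rho(C)$ contains no nonzero compact operators. Otherwise $\rho$ would be the only faithful irreducible representation of $C$ up to equivalence, and some unitary would intertwine $\rho$ and $\rho\circ\hat\alpha_1$. This unitary commutes with $\pi(A)$, so it is a scalar, which is absurd. It follows that $\rho$ is faithful on the separable unital algebra $A+C\subseteq M(C)$, and that $\rho(A+C)$ contains no nonzero compact operators.

Fix $p\in\bbR$. By Voiculescu's theorem (\cite{Voi}) there are unitaries $v_n\in B(H_\pi)$ such that
\[
\lim_n\|\rho(c)v_n-v_n\rho(\hat\alpha_p(c))\|=0\qquad(c\in A+C).
\]
Fix $a_1,\dots,a_m\in A$, $\e>0$ and $r>0$. Let $e=\lambda_f$, where $f$ is a probability density so concentrated at $0$ that $\|[a_j,e]\|<\e$ for all $j$. Then $x_n=\rho(e)v_n$ has norm $1$ and $\limsup_n\|[\pi(a_j),x_n]\|<\e$. The set $\{\lambda_te:0\leq t\leq r\}$ is compact, and $\hat\alpha_p(e)$ commutes with $\lambda_t$. Hence
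\[
\lim_n\sup_{0\leq t\leq r}\|u_tx_nu_t^*-e^{ipt}x_n\|=0 .
\]

Let $g(t)=r^{-1}e^{-ipt}1_{[0,r]}(t)$. By Lemma~\ref{L.int}, $\|(\alpha_g)^{**}(x_n)-x_n\|\to0$. For a large $n$ we can therefore apply Lemma~\ref{L.Day} to $x_n$, $\Psi_0=\alpha_g$ and $\Psi_j=[a_j,\alpha_g(\cdot)]$. If $y\in A$ is the resulting contraction, then $x=\alpha_g(y)$ satisfies
\[
1-\e<\|x\|\leq1,\qquad\|[a_j,x]\|<\e,\qquad\|\alpha_t(x)-e^{ipt}x\|\leq2|t|/r .
\]
Let $\e\to0$ and $r\to\infty$, and let the $a_j$ exhaust a dense subset of $A$. The resulting sequence is equicontinuous, and it represents an element as in (2).

\smallskip
(2)$\Rightarrow$(3). Fix $p$ and $x$ as in (2). Then $cx=x\hat\alpha_p(c)$ for all $c\in C$, and therefore $\{c\in C:xc=0\}$ is an ideal of $C$. It is $\hat\alpha$-invariant because $\hat\alpha$ fixes $A$. It is proper: if $g$ is a compactly supported probability density, then testing on elementary tensors in a regular representation shows that $x\lambda_g\neq0$. Hence this ideal is zero.

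If $m\in M_c$ commutes with $x$, then
\[
x\hat\alpha_p(m)\hat\alpha_p(c)=mcx=xm\hat\alpha_p(c)\qquad(c\in C),
\]
and so $\hat\alpha_p(m)=m$. By Landstad's theorem (\cite[\S7.8]{Ped}), the $\hat\alpha$-invariant elements of $M_c$ are exactly the elements of $A$. This proves one inclusion, and the other is trivial.

\smallskip
(3)$\Rightarrow$(4). If $\alpha_t$ is trivial on $A'\cap\AU$ then (3) implies $\lambda_t\in A$, and hence $t=0$.

\smallskip
(4)$\Rightarrow$(1). Inner automorphisms are trivial on $A'\cap\AU$, so $\alpha$ is outer. Suppose $p$ is in the Arveson spectrum of $\alpha$ on $A'\cap\AU$, and $B$ is a nonzero invariant hereditary subalgebra of $A$. For $\delta>0$ choose nonzero $x\in A'\cap\AU$ and $b\in B$ with spectra in $[p-\delta,p+\delta]$ and $[-\delta,\delta]$, respectively. The ideal $\{a\in A:xa=0\}$ is zero, so $bxb^*=xbb^*$ is a nonzero element of $B^{\cU}\cap\AU$. Its spectrum lies in $[p-3\delta,p+3\delta]$, and therefore the spectrum of $\alpha$ on $B$ meets this interval. As $\delta$ and $B$ were arbitrary, $p$ is in the Connes spectrum.

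The Connes spectrum is a closed subgroup of $\bbR$. If it were proper, the flow on $A'\cap\AU$ would be periodic, contradicting (4).
\end{proof}

\section{Concluding remarks}\label{S.last}

The following familiar examples show that the statement of Theorem~\ref{T1} cannot be simplified. Let $A$ be an irrational rotation algebra, generated by unitaries with $uv=e^{2\pi i\theta}vu$, and let $\alpha_t(u)=e^{2\pi it}u$ and $\alpha_t(v)=e^{2\pi i\nu t}v$. If $\nu=\theta$ then $\alpha_1=\Ad u$, condition (3) fails, and there is no covariant irreducible representation. For all but countably many $\nu$ the flow is outer and the trace is its only invariant state. The perturbation in condition (2) is therefore necessary.

The elements in condition (2) of Theorem~\ref{T3} cannot in general be taken to be unitaries. On a UHF algebra this is prevented by the homomorphism used in the proof of Corollary~\ref{C2}. Thus Theorem~\ref{T3} does not assert the Rokhlin property, although the corresponding statement for II$_1$ factors does.

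Our proof does not settle Kishimoto's problem for nonunital algebras. The construction in Proposition~\ref{P.min} starts from an invariant state of $A$, and without a unit such a state need not exist.

\begin{question}
Does every outer flow on a separable, simple, stably projectionless \cstar-algebra have a covariant irreducible representation?
\end{question}

\end{document}
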